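\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\sF}{\mathcal F}
\newcommand{\sW}{\mathcal W}
\newcommand{\sR}{\mathcal R}
\newcommand{\hh}{\hat h}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Prep}{\mathrm{Prep}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Spec}{\mathrm{Spec}\,}

\begin{document}
\title[Uniform Manin--Mumford bounds for lifts of Frobenius]{Uniform polynomial bounds in the dynamical Manin--Mumford problem for lifts of Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a lift of Frobenius on $\P^N_{\C_p}$. We show that the preperiodic points on a subvariety of degree $D$ are covered by preperiodic subvarieties of it whose total degree is at most $D^C$, where $C$ depends only on $F$. For periodic points we obtain a bound of the optimal order. When $F$ has algebraic coefficients, we also prove a uniform Bogomolov theorem with a polynomial height gap. The main step shows that a subvariety with many small points solves a system of differential equations of bounded order and polynomial degree over the field of definition of $F$.
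\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Fix a prime $p$. Let $\C_p^{\circ}$ be the ring of integers of $\C_p$ and $\C_p^{\circ\circ}$ its maximal ideal. As in Xie's paper \cite{Xie}, a \emph{lift of Frobenius} on $\P^N_{\C_p}$ is an endomorphism
\begin{equation}\label{eqF}
F=[x_0^q+f_0:\dots:x_N^q+f_N],
\end{equation}
where $q>1$ is a power of $p$ and the $f_i$ are forms of degree $q$ with coefficients in $\C_p^{\circ\circ}$. We write $\Per$ and $\Prep$ for its sets of periodic and preperiodic points. Subvarieties are closed and reduced, and may be reducible. The degree of a subvariety is the sum of the degrees of its geometric components. Throughout, $D\geq 2$ is an integer.

\subsubsection*{Dynamical Manin--Mumford conjecture}
Zhang \cite{Zh} conjectured that, for a polarized endomorphism, an irreducible subvariety with a Zariski dense set of preperiodic points is preperiodic. The general statement has to be amended \cite{GTZ}. Known cases include split maps of $(\P^1)^n$ \cite{GNY} and many polynomial maps of the plane \cite{DFR}.

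The main theorem of \cite{Xie} treats periodic points of lifts of Frobenius: if $V$ is irreducible and $V\cap\Per$ is dense in $V$, then $V$ is periodic. It extends a result of Medvedev and Scanlon \cite{MS}, and Peng \cite{Pe} adapted the method to certain lifts of $p$-th powers. That theorem leaves out the strictly preperiodic points, and it gives no bound on the closure of $V\cap \Per$.

One would like a bound which involves only the degree of $V$. For torsion points of tori, such bounds go back to Bombieri and Zannier \cite{BZ}. Polynomial ones are given in \cite{DP,AV}, and Mart\'inez \cite{Ma} found the optimal order. These proofs use the group law. Without a group law, uniform bounds were recently obtained by Ji and Yap \cite{JY} for split maps with at most one exceptional factor, and by Gauthier and Taflin \cite{GT} for general regular polynomial maps, away from a hypersurface. Our main result is a uniform polynomial bound for all preperiodic points of every lift of Frobenius.

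\begin{thm}\label{thmmain}
Let $F$ be a lift of Frobenius on $\P^N_{\C_p}$. There is a constant $C=C(F)$ with the following property. For every subvariety $V\subseteq\P^N_{\C_p}$ of degree at most $D$, the Zariski closure of $V\cap\Prep$ is a union of irreducible preperiodic subvarieties $Z_1,\dots,Z_m$ with
$$\deg Z_1+\dots+\deg Z_m\leq D^C.$$
\end{thm}

For example, an irreducible curve of degree at most $D$ is preperiodic as soon as it contains more than $D^C$ preperiodic points. Neither the height nor the field of definition of $V$ enters the bound.

\subsubsection*{The optimal bound for periodic points}
In the situation of \cite[Theorem 1.1]{Xie} we determine the exact order of growth.

\begin{thm}\label{thmper}
Let $F$ be a lift of Frobenius on $\P^N_{\C_p}$. There is a constant $c=c(F)$ with the following property. Let $V$ be cut out by forms of degree at most $\delta$, where $\delta\geq1$. Then the $j$-dimensional components of the Zariski closure of $V\cap\Per$ are periodic, and their total degree is at most $(c\delta)^{N-j}$.
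\end{thm}

For $j=0$ the exponent is optimal for every $F$. Indeed, the fixed locus of $F^n$ is cut out in degree $q^n+1$, and it has one point above each point of $\P^N(\mathbb F_{q^n})$. For the power map the exponent is optimal for every $j$, as the equations $x_1^\delta=\dots=x_{N-j}^\delta=x_0^\delta$ with $p\nmid\delta$ show.

We expect the bound of Theorem \ref{thmper} to hold for preperiodic points too, but we do not prove this. The exponent which we obtain in Theorem \ref{thmmain} depends on $F$.

\subsubsection*{Dynamical Bogomolov conjecture}
When $F$ has algebraic coefficients, let $\hh=\lim q^{-n}h\circ F^n$ be its canonical height.

\begin{thm}\label{thmbog}
Let $F$ be a lift of Frobenius with algebraic coefficients. There is a constant $C=C(F)$ with the following property. Let $V\subseteq\P^N_{\Qb}$ be irreducible of degree at most $D$, and assume that the sequence $\deg F^n(V)$ is unbounded. Then the points $x\in V(\Qb)$ with $\hh(x)\leq D^{-C}$ lie on a hypersurface of degree at most $D^C$ which does not contain $V$.
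\end{thm}

It would not suffice to assume that $V$ is not preperiodic. For the power map, one can translate a subtorus by points of arbitrarily small height.

\subsubsection*{Overview of the proofs}
By specialization we may work over a number field $K$. Suppose that $V$ is irreducible of dimension $r$, and that its small points cannot be separated from $V$ by a form of degree $D^C$.

The Frobenius congruence makes certain interpolation determinants $p$-adically small. This has two consequences. First, $\deg F^\ell(V)$ stays below a fixed power of $D$ for a long time. Second, $V$ is preperiodic if it has only polynomially many conjugates over $K$. This use of the congruence goes back to Dobrowolski \cite{Do} and Amoroso--David \cite{AD}. For polynomials in one variable, Mello \cite{Me} combines it with the contraction of residue discs at a single prime, and Proposition \ref{prorational} is a higher-dimensional relative of his argument. Bases of forms built from iterates, which we also use, appear in the work of Baker \cite{Ba} and Looper \cite{Lo}.

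The main difficulty is that $V$ may have arbitrarily many conjugates. We compare the Taylor expansions of $V$ and $F^\ell(V)$ at small points. Both have height $O(\log D)$, independently of $\ell$. Since $F^\ell$ contracts, the derivatives of $V$ of some bounded order are $p$-adically very close to rational functions, over $K$, of the lower ones. A rationality criterion turns this approximation into an exact system of differential equations. Hence the conjugates of $V$ lie in one family, of bounded dimension $M$ and polynomial degree.

It follows that $V^k$ lies in a $K$-variety of dimension at most $M+kr$ and polynomial degree, which we can arrange to be preperiodic. For $k>M$, we recover $V$ as a component of a fibre of one of its projections.

Theorem \ref{thmper} has a separate and shorter proof. It combines the Galois argument of Scanlon reported in \cite[Section 4]{Xie} with the interpolation and induction method of \cite{AV,Ma}.

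\subsubsection*{The plan of the paper}
Section \ref{secpre} sets up the tools. Section \ref{seccong} draws the two consequences of the Frobenius congruence, and Section \ref{secdiff} constructs the differential equations. Theorems \ref{thmmain} and \ref{thmbog} are proved in Section \ref{secprep}, and Theorem \ref{thmper} in Section \ref{secper}. The appendix contains the specialization lemma.

\section{Preliminary: Hilbert functions and heights}\label{secpre}
\subsection{Degrees and Hilbert functions}
We use the following standard facts in characteristic zero.
\begin{itemize}
\item A subvariety $Y$ of degree at most $D$ is cut out by forms of degree $D$, over any field of definition. If $Y$ has pure codimension $m$, their differentials have rank $m$ at its generic points.
\item The common zero set in $Y$ of any family of forms of degree at most $L$ has degree at most $L^{\dim Y}\deg Y$ (B\'ezout's inequality).
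\item Products of projective spaces carry the Segre embedding. Projecting to some of the factors does not increase degrees.
\end{itemize}

\begin{lem}\label{lemgrowth}
Let $z=(z_1,\dots,z_N)$ and $b=(b_1,\dots,b_M)$ be elements of a commutative algebra over a field, and let $L,T\geq1$ be integers. Let $\sF_i$ be the span of the $z^\alpha b^\beta$ with $|\alpha|\leq iL$ and $|\beta|\leq iT$. Then $\dim\sF_i\leq(2i)^{N+M}\dim\sF_1$.
\end{lem}
\begin{proof}
Choose a monomial order refining the weight $|\alpha|/L+|\beta|/T$. Call a monomial standard if its value is not in the span of the values of smaller monomials. Divisors of standard monomials are standard. The standard monomials of weight at most $t$ give a basis of the span of all monomials of weight at most $t$.

Dividing the exponents by $2i$ and rounding down sends standard monomials of weight at most $2i$ to standard monomials of weight at most $1$. The fibres of this map have at most $(2i)^{N+M}$ elements.
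\end{proof}

Let $H_Y$ be the Hilbert function of $Y\subseteq\P^N$. The lemma with $M=0$, in an affine chart meeting every component, gives
\begin{equation}\label{eqdouble}
H_Y(2L)\leq 4^NH_Y(L).
\end{equation}
If $Y$ is irreducible of dimension $r<N$, a general projection to $\P^{r+1}$ shows that
\begin{equation}\label{eqlower}
\deg Y>L\quad\Longrightarrow\quad H_Y(L)\geq\binom{L+r+1}{r+1}.
\end{equation}

\subsection{Heights}
The letter $w$ denotes an embedding $\Qb\to\C_v$, where $v$ is a place of $\Q$. For each $v$ we give the set of these embeddings its Galois invariant probability measure. The product formula then reads $\int\log|a|_w\,dw=0$ for $a\in\Qb^\times$. Vectors and matrices carry the maximum norm, and we put
$$h(a)=\int\log\|a\|_w\,dw\quad(a\neq0),\qquad h^+(a)=\int\log\max(1,\|a\|_w)\,dw.$$
If a tuple $a'$ is obtained from $a$ by evaluating a fixed list of rational functions over $\Q$, then $h^+(a')=O(h^+(a)+1)$.

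We need the absolute Siegel lemma, a consequence of Zhang's theorem on successive minima. The following form results from \cite[Lemme 4.7]{DP} and Hadamard's inequality.

\begin{thm}\label{thmsiegel}
Let $t\geq1$. Any $R$ independent linear forms on $\Qb^{R+t}$ of height at most $H$ have a nonzero common zero of height at most $\frac Rt\big(H+\log(R+t)\big)+\log t+1$.
\end{thm}

\subsection{Lifts of Frobenius over number fields}
Fix a finite extension $E\subset\C_p$ of $\Q_p$, a power $q>1$ of the cardinality of its residue field, and $B\geq1$. Let $\pi$ be a uniformizer of $E$, and put $\rho=|\pi|$.

Let $F$ be given by \eqref{eqF}, where now the tuple $\mathbf f$ of coefficients of the $f_i$ lies in a number field $K$. Let $\sW$ be the set of embeddings $\Qb\to\C_p$ which send $K$ into $E$ and satisfy $\|\mathbf f\|_w\leq\rho$. It is stable under $\Gal(\Qb/K)$. We call $(K,F)$ \emph{admissible of type $(N,E,q,B)$} if $h^+(\mathbf f)\leq B$ and $\sW$ has measure at least $1/B$.

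We fix such a pair until the end of the proof of Proposition \ref{profibre}. \emph{All constants depend only on the type}, unless a subscript shows a further dependence. The value of $c$ may change from line to line, and $C_1,\dots,C_4$ are positive integers.

We also write $F$ for the polynomial map of $\A^{N+1}$ given by \eqref{eqF}. Its resultant is nonzero, being a unit at $w\in\sW$. The usual resultant estimates give numbers $c_w\geq0$ with $\int c_w\,dw\leq c$ such that
\begin{equation}\label{eqlocal}
\big|\log\|Fz\|_w-q\log\|z\|_w\big|\leq c_w,\qquad
\frac{\|Fz'-Fz\|_w}{\|Fz\|_w}\leq e^{c_w}\frac{\|z'-z\|_w}{\|z\|_w}
\end{equation}
whenever $z,z'\in\C_v^{N+1}$, $z\neq0$ and $\|z'-z\|_w\leq\|z\|_w$. We take $c_w\geq\log2$ for archimedean $w$. The function $g_w=\lim q^{-j}\log\|F^j\|_w$ differs from $\log\|\cdot\|_w$ by at most $c_w$, and $\hh=\int g_w\,dw$. In particular $|\hh-h|\leq c$.

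Let $L\geq2$. For $\alpha\in\Z_{\geq0}^{N+1}$ with $|\alpha|=L$, write $\alpha_i=\sum_j\alpha_{ij}q^j$ in base $q$, and set
$$e_\alpha=\prod_{i,j}\big((F^j)_i\big)^{\alpha_{ij}}.$$
At $w\in\sW$ we have $e_\alpha\equiv x^\alpha\bmod\pi$. So the $e_\alpha$ form a basis of the forms of degree $L$ over $K$, and a basis of the integral forms at each $w\in\sW$. We write $e(x)=(e_\alpha(x))_\alpha$. For $w\in\sW$ we have $\|e(x)\|_w=\|x\|_w^L$.

\begin{lem}\label{lembasis}
Let $x$ be an algebraic point of a standard affine chart of $\P^N$. The vector of all Taylor coefficients of order at most $n$ of all the $e_\alpha$ at $x$ has height at most $L\hh(x)+c(n+1)\log L$.
\end{lem}
\begin{proof}
Represent points of the chart by vectors with the corresponding coordinate equal to $1$, so that $\|x\|_w\geq1$. Put $t=\lfloor\log_qL\rfloor$. On the polydisc $\|z-x\|_w\leq e^{-tc_w}$, the estimate \eqref{eqlocal} gives $\|F^jz-F^jx\|_w\leq\|F^jx\|_w$ for $j\leq t$. Hence $\log\|F^jz\|_w\leq q^jg_w(x)+2c_w$.

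Each $e_\alpha$ has at most $(N+1)q(t+1)$ factors. By Cauchy's inequalities, the logarithm of the norm of our vector is at most
$$Lg_w(x)+2(N+1)q(t+1)c_w+ntc_w.$$
It remains to integrate over $w$.
\end{proof}

\begin{lem}\label{lemdet}
Let $v_1,\dots,v_R$ be linearly independent vectors over $\Qb$, and let $\tau\geq0$. Suppose that for each $w\in\sW$ there are vectors $v_{1,w},\dots,v_{R,w}$ over $\C_p$, spanning a space of dimension at most $R'$, such that
$$\|v_i-v_{i,w}\|_w\leq\rho^\tau u_{i,w}\|v_i\|_w,\qquad u_{i,w}\geq1.$$
Then
$$\Big(1-\frac{R'}R\Big)\tau\leq c\max_i\Big(h(v_i)+\int_{\sW}\log u_{i,w}\,dw+\log R\Big).$$
\end{lem}
\begin{proof}
We may assume $R'<R$. Let $\Delta$ be a nonzero maximal minor of the matrix with rows $v_i$. At every $w$ we have $|\Delta|_w\leq\prod\|v_i\|_w$, up to a factor $R!$ when $w$ is archimedean.

At $w\in\sW$, write $v_i=v_{i,w}+(v_i-v_{i,w})$ and expand by multilinearity. A nonzero term contains at least $R-R'$ differences, so
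$$|\Delta|_w\leq\rho^{\tau(R-R')}\prod_i u_{i,w}\|v_i\|_w.$$
The product formula gives the claim with $c=B/\log(1/\rho)$.
\end{proof}

The hypothesis at $w$ is unchanged when $v_i$ is multiplied by a scalar. So for $v_i=e(x_i)$ we may check it with $\|x_i\|_w=1$.

\subsection{Rich subsets}
Let $\Lambda\geq1$. A set $S\subseteq Y(\Qb)$ is \emph{$\Lambda$-rich in $Y$} if $\hh\leq1/\Lambda$ on $S$, and every form of degree at most $\Lambda$ which vanishes on $S$ vanishes on $Y$. In that case $F^j(S)$ is $q^{-j}\Lambda$-rich in $F^j(Y)$ when $q^j\leq\Lambda$. Also, for $L\leq\Lambda$, the vectors $e(x)$ with $x\in S$ span a space of dimension $H_Y(L)$, and they have height at most $c\log L$.

\begin{lem}\label{lemhull}
Let $A\geq1$ be an integer. Let $V$ be an irreducible subvariety over $\Qb$, contained in a $K$-subvariety $X\subseteq\P^N$ of degree at most $D$. There are an integer $D'$ with $D\leq D'\leq D^{(A+1)^N}$ and a $K$-irreducible $Y$ with $V\subseteq Y\subseteq X$ such that:
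\begin{itemize}
\item $\deg Y\leq D'$;
\item every form over $K$ of degree at most $D'^A$ which vanishes on $V$ vanishes on $Y$.
\end{itemize}
If $S$ is $D'^A$-rich in $V$, then $\Gal(\Qb/K)S$ is $D'^A$-rich in $Y$.
\end{lem}
\begin{proof}
Start with $D'=D$ and a $K$-component $Y$ of $X$ containing $V$. If some form violates the second condition, intersect $Y$ with its zero set, keep a $K$-component containing $V$, and replace $D'$ by $D'^{A+1}$. The dimension drops, so this happens at most $N$ times. The last assertion holds because the forms vanishing on a Galois stable set are spanned by forms over $K$.
\end{proof}

\section{Consequences of the Frobenius congruence}\label{seccong}
We represent points of $\P^N(\C_p)$ by vectors of norm $1$. Let $d(x,y)$ be the least distance between such representatives. At $w\in\sW$, the binomial formula gives
\begin{equation}\label{eqcontract}
d(Fx,Fy)\leq\max\{d(x,y)^q,\ \rho\, d(x,y)\}.
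\end{equation}

\begin{lem}\label{lemnoether}
Let $Y\subseteq\P^N_{\C_p}$ have pure dimension $r$ and degree at most $D$.
\begin{enumerate}
\item There is a basis $l_0,\dots,l_N$ of the linear forms over $\C_p^\circ$ such that $\max_{i\leq r}|l_i|=1$ on $Y$.
\item Let $l_0,\dots,l_r$ be linear forms with no common zero on $Y$. Let $l$ be a linear form with $|l|\leq\gamma\max_{i\leq r}|l_i|$ on $Y$, where $\gamma\geq1$. Then $P(l_0,\dots,l_r,l)$ vanishes on $Y$ for some form $P$ of degree $D$ which is monic of degree $D$ in the last variable and has $\|P\|\leq\gamma^D$.
\end{enumerate}
\end{lem}
\begin{proof}
The reduction of $Y$ has dimension $r$, so it misses a linear subspace of codimension $r+1$. This gives (1).

In (2), the image of $Y$ in $\P^{r+1}$ is a hypersurface of degree at most $D$ which misses $[0:\dots:0:1]$. Take its monic equation in the last variable. The coefficients are elementary symmetric functions of the roots, so they are bounded by $\gamma^D$ on the unit polydisc. Finally, multiply by a power of the last variable.
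\end{proof}

\subsection{Degrees of the iterates}
\begin{pro}\label{prodegree}
There is a constant $C_1$ with the following property. If $\ell\geq0$, and $V$ is irreducible of degree at most $D$ and has a $q^\ell D^{C_1}$-rich subset $S$, then $\deg F^\ell(V)\leq D^{C_1}$.
\end{pro}
\begin{proof}
We may assume $r=\dim V<N$. Put $L=D^{C_1}$ and $R=H_{F^\ell(V)}(L)$. Choose $R$ points of $F^\ell(S)$ whose vectors $e(x)$ are independent.

Fix $w\in\sW$. Lemma \ref{lemnoether} gives integral coordinates $l_0,\dots,l_N$ and, for $i>r$, integral forms $P_i(l_0,\dots,l_r,l_i)$ which vanish on $V$ and are monic of degree $D$ in $l_i$. Raise the coefficients of the $l_i$ and of the $P_i$ to the power $q^\ell$. We obtain integral coordinates $l'_i$ and forms $P'_i(l'_0,\dots,l'_r,l'_i)$. For $x\in V$, the value of $P'_i$ at $F^\ell x$ is congruent modulo $\pi$ to the $q^\ell$-th power of the value of $P_i$ at $x$. So $|P'_i|\leq\rho$ on $F^\ell(V)$.

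Let $T\geq1$ be an integer, and divide $e_\alpha$ successively by the monic polynomials $(P'_i)^T$. The remainder differs from $e_\alpha$ by at most $\rho^T$ on $F^\ell(V)$. It has degree less than $DT$ in each of $l'_{r+1},\dots,l'_N$. Thus the remainders lie in a space of dimension at most $R'=(DT)^N(L+1)^r$.

Lemma \ref{lemdet} gives $(1-R'/R)T\leq c\log L$. Taking $T=\lceil2c\log L\rceil$, we get $R\leq2R'$. If $C_1$ is large, then $2R'<\binom{L+r+1}{r+1}$ for all $D\geq2$, and \eqref{eqlower} applies.
\end{proof}

\subsection{Subvarieties defined over $K$}
\begin{pro}\label{prorational}
There is a constant $C_2$ with the following property. If $Y$ is $K$-irreducible of degree at most $D$ and has a $D^{C_2}$-rich subset $S$, then $F^{j+1}(Y)=F^j(Y)$ for some $j\leq C_2\log D$.
\end{pro}
\begin{proof}
Put $Y_j=F^j(Y)$ and $r=\dim Y$. Fix $w\in\sW$. We first show that $Y_{j+1}$ lies close to $Y_j$.

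Let $z=F(y)$ with $y\in Y(\C_p)$. The forms of degree $D$ vanishing on $Y$ have an orthonormal basis with coefficients in $E$. Each member $P$ of this basis satisfies $P(z)\equiv P(y)^q=0\bmod\pi$. Hence $|P(z)|\leq\rho\|P\|$ for all forms $P$ of degree $D$ vanishing on $Y$.

Suppose that $z\notin Y$, and let $\eta>0$ be its distance to $Y$. Choose integral coordinates with $z=[1:0:\dots:0]$. Apply Lemma \ref{lemnoether}(1) to the projection of $Y$ from $z$. We get integral linear forms $l_0,\dots,l_r$ which vanish at $z$ and satisfy $\max|l_i|\geq\eta$ on $Y$. Lemma \ref{lemnoether}(2), with $l=x_0$, now gives a form of norm at most $\eta^{-D}$ which vanishes on $Y$ and equals $1$ at $z$. So $\eta^D\leq\rho$.

In every case, $z$ is within $\rho^{1/(2D)}$ of a point of $Y$. By \eqref{eqcontract}, this distance becomes at most $\rho$ after $\lceil\log_q2D\rceil$ iterations, and each further iteration gains a factor $\rho$. Thus every point of $Y_{j+1}$ is within $\rho^{j-\log_q2D}$ of a point of $Y_j$.

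Put $D_1=D^{C_1+1}$ and $L=2D_1$. Below we only use indices $j\leq c\log D$, with $c$ independent of $C_2$. If $V$ is a geometric component of $Y$, then $S\cap V$ is $(D^{C_2}-D)$-rich in $V$, as one sees by multiplying by a form of degree $D$ which vanishes on the other components only. So, for large $C_2$, Proposition \ref{prodegree} gives $\deg Y_j\leq D_1$, and $F^j(S)$ is $L$-rich in $Y_j$, for all these indices.

Let $R=H_{Y_j\cup Y_{j+1}}(L)$ and $R'=H_{Y_j}(L)$. Choose $R$ independent vectors $e(x)$ with $x\in F^j(S)\cup F^{j+1}(S)$, and approximate each $x$ by a point of $Y_j$. Lemma \ref{lemdet} gives
$$(1-R'/R)(j-\log_q2D)\leq c\log L.$$
Hence there is a constant $A$ such that $R-R'\leq4^{-N-1}R$ for $j\geq A\log D$.

Suppose that $Y_{j+1}\neq Y_j$ for such a $j$. Both are $K$-irreducible of dimension $r$, so some form of degree $D_1$ vanishes on $Y_j$ and on no component of $Y_{j+1}$. Its multiples show that $H_{Y_{j+1}}(D_1)\leq R-R'$. By \eqref{eqdouble},
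$$H_{Y_{j+1}}(L)\leq4^N(R-R')\leq R/4\leq\tfrac12H_{Y_j}(L).$$
Since $1\leq H_{Y_j}(L)\leq(L+1)^N$, this holds for at most $N\log_2(L+1)$ consecutive values of $j$.
\end{proof}

\section{Differential equations}\label{secdiff}
This section proves the following result, which removes the dependence on the field of definition of $V$.

\begin{pro}\label{profamily}
There are constants $M$ and $C_3$ with the following property. Let $V\subseteq\P^N_{\Qb}$ be irreducible of degree at most $D$, with a $D^{C_3}$-rich subset $S$. Then there are polynomials $P_\nu(U,x)\in K[U_1,\dots,U_M,x_0,\dots,x_N]$, homogeneous in $x$ and of total degree at most $D^{C_3}$, and a point $u_0\in\Qb^M$, such that the forms $P_\nu(u_0,x)$ cut out $V$.
\end{pro}

\subsection{Heights of Taylor coefficients}
\begin{lem}\label{lemjets}
Let $K'$ be $K$ or $\Qb$. Let $Y$ be $K'$-irreducible, of codimension $m$ and degree at most $D$, with a $2D$-rich subset. Fix a standard affine chart meeting $Y$. There are polynomials $Q_1,\dots,Q_m$ over $K'$ of degree at most $2D$ which vanish on $Y$, have generically independent differentials on $Y$, and satisfy the following.

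Let $x\in Y(\Qb)$ be a point of the chart where these differentials are independent and $\hh(x)\leq1/D$. Write the germ of $Y$ at $x$ as a graph over some of the coordinates. Then the tuple of Taylor coefficients of order at most $n$ of this graph has $h^+\leq c_n\log D$.
\end{lem}
\begin{proof}
Put $L=2D$ and $R=H_Y(L)$. Define the height of a form of degree $L$ by its coordinates in the basis $(e_\alpha)$. The space $I$ of forms of degree $L$ vanishing on $Y$ is defined by $R$ independent linear equations of height at most $c\log L$. For a constant $A$, let $I'$ be the span of the elements of $I$ of height at most $A\log L$. It is Galois stable, hence defined over $K'$. Put $t=\dim I/I'$.

Suppose that $t>0$. Choose a complement of $I'$ in the space of all forms which is spanned by some of the $e_\alpha$. It has dimension $R+t$, and the $R$ equations remain independent on it. A nonzero solution in this complement is not in $I'$, so Theorem \ref{thmsiegel} gives
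$$A\log L<c(R/t+1)\log L.$$
We may therefore fix $A$ so that $t<4^{-N}R$. By \eqref{eqdouble}, we then have $t<H_Y(D)$.

We claim that the differentials of the elements of $I'$ have generic rank $m$ on $Y$. If not, choose a form $P$ of degree $D$ over $K'$, vanishing on $Y$, whose differential is generically outside their span. By conjugation this holds on every component. For any form $Q$ of degree $D$ we have $d(PQ)=Q\,dP$ on $Y$. So $PQ\in I'$ only if $Q$ vanishes on $Y$. This gives $t\geq H_Y(D)$, a contradiction.

Choose the $Q_i$ in $I'$. At a point $x$ as in the statement, there are $m$ elements of $I$ of height at most $A\log L$ with independent differentials. They define the germ of $Y$. By Lemma \ref{lembasis}, the Taylor coefficients of order at most $n$ of each of them form a vector of height at most $c_n\log D$. After scaling one entry to $1$, the same bound holds for $h^+$. The Taylor coefficients of the graph are universal rational functions of these entries.
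\end{proof}

\subsection{A rationality criterion}
Let $V$ be irreducible, and let $z=(z_1,\dots,z_N)$ be the coordinates of a standard chart meeting $V$. Let $b=(b_1,\dots,b_M)$ be elements of $\Qb(V)$. For $L\geq2$ and $T\geq1$, define the $K$-vector spaces $\sF_i\subset\Qb(V)$ as in Lemma \ref{lemgrowth}. Fix $i_0=i_0(N,M)$ with $(3/2)^{i_0-1}>(2i_0)^{N+M}$.

\begin{lem}\label{lemrational}
Let $a,a'\in\Qb(V)$, where $a'$ is a quotient of two elements of $\sF_1$. Let $S_0\subseteq V(\Qb)$ be a set of points where $z,b,a,a'$ are regular and $\hh\leq1/L$. Assume that no nonzero element of $\sF_{i_0}+a\sF_{i_0}$ vanishes on all of $S_0$. Assume also that there are $H\geq1$ and $H',\tau\geq0$ such that every $x\in S_0$ satisfies
$$h^+(a(x),b(x))\leq H,\qquad |a(x)-a'(x)|_w\leq\rho^\tau u_{x,w}\quad(w\in\sW),$$
where $u_{x,w}\geq1$ and $\int_{\sW}\log u_{x,w}\,dw\leq H'$. Then either $a$ is a quotient of two elements of $\sF_{i_0}$, or
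$$\tau\leq c(H'+\log L)+c_{M,T}H.$$
Here $c$ does not depend on $M$ or $T$.
\end{lem}
\begin{proof}
By Lemma \ref{lemgrowth}, there is $1\leq i<i_0$ with $\dim\sF_{i+1}\leq\frac32R$, where $R=\dim\sF_i$. Choose a basis $\theta_1,\dots,\theta_R$ of $\sF_i$ among the functions $e_\alpha b^\beta$ with $|\alpha|=iL$ and $|\beta|\leq iT$.

Assume that $a$ is not a quotient of elements of $\sF_{i_0}$. Then the $2R$ functions $\theta_j,a\theta_j$ are independent over $K$, and so are their restrictions to $S_0$. Consider the vectors
$$\sigma\big(\theta_j(x),\,a(x)\theta_j(x)\big)_{j\leq R},\qquad x\in S_0,\ \sigma\in\Gal(\Qb/K).$$
Their span is defined over $K$, and no nonzero linear form over $K$ kills it. So we can choose $2R$ of them which are independent. By Lemma \ref{lembasis}, their heights are at most $i_0+c\log(i_0L)+(i_0T+1)H$.

Replace $a$ by $a'$ in these vectors. The new vectors satisfy every $K$-linear relation among the functions $\theta_j,a'\theta_j$. Multiplication by the denominator of $a'$ embeds $\sF_i+a'\sF_i$ in $\sF_{i+1}$. Hence the new vectors span a space of dimension at most $\frac32R$.

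The relative error at $w\in\sW$ is at most $\rho^\tau u_{x,w\sigma}$. The result follows from Lemma \ref{lemdet} and the bound $R\leq(i_0L+1)^N(i_0T+1)^M$.
\end{proof}

\subsection{Proof of Proposition \ref{profamily}}
Put $r=\dim V$. The case $r=N$ is trivial, and for $r=0$ we use the equations $U_ix_j=U_jx_i$ in $N+1$ parameters. So assume $0<r<N$.

We shall choose three integer constants $n\geq2$, $A$ and $A'$, in this order. Apply Lemma \ref{lemhull} to $V\subset\P^N$ with exponent $A'$, and rename $D'$ as $D$. With $C_3=A'(A'+1)^N$, we are reduced to the following situation:
\begin{itemize}
\item $V\subseteq Y$, where $Y$ is $K$-irreducible of degree at most $D$;
\item every form over $K$ of degree at most $D^{A'}$ which vanishes on $V$ vanishes on $Y$;
\item $S$ is $D^{A'}$-rich in $V$, and its conjugates are $D^{A'}$-rich in $Y$.
\end{itemize}
We must find the $P_\nu$ in degree at most $D^{A'}$.

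Call a quantity \emph{moderate} if it is bounded by a power of $D$ whose exponent depends only on the type, $n$ and $A$. Only finitely many such exponents occur, and $A'$ is chosen to exceed all of them. Put $\ell=\lceil A\log D\rceil$ and $V'=F^\ell(V)$. Then $q^\ell$ is moderate, so Proposition \ref{prodegree} gives $\deg V'\leq D^{C_1}$. Lemma \ref{lemjets} applies to $V$, $Y$ and $V'$, in the last case with $D^{C_1}$ in place of $D$. Denote the resulting systems of polynomials by $Q^V$, $Q^Y$ and $Q^{V'}$. The system $Q^Y$ is defined over $K$.

\medskip\noindent\emph{Step 1: an approximate differential equation.}
Choose standard charts meeting $V$ and $V'$. Split their coordinates as $z=(s,y)$ and $z'=(s',y')$, where $s$ and $s'$ are transcendence bases of $\Qb(V)$ and $\Qb(V')$. In these charts, write $F^\ell$ as $G=(G_1,G_2)$.

For a general $x\in V$, move $x$ and $F^\ell x$ to the origin. The germs of $V$ and $V'$ become graphs
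$$y=\varphi(s)=\sum_{i\geq1}\varphi_i(s),\qquad y'=\psi(s')=\sum_{i\geq1}\psi_i(s'),$$
with $\varphi_i,\psi_i$ homogeneous of degree $i$. We regard their coefficients as rational functions of $x\in V$. They satisfy
\begin{equation}\label{eqgraph}
G_2(s,\varphi(s))=\psi\big(G_1(s,\varphi(s))\big),\qquad Q^Y(s,\varphi(s))=0.
\end{equation}

Let $b$ be the tuple of coefficients of $\varphi_1,\dots,\varphi_{n-1}$. Call an element of $\Qb(V)$ \emph{explicit} if it is a quotient of two polynomials in $(z,b)$ over $K$, of degree at most $c_nq^\ell D$ in $z$ and at most $c_n$ in $b$. Up to enlarging $c_n$, this property survives any number of field operations bounded in terms of $n$ and $N$. The Taylor coefficients of order at most $n$ of $G$ and $Q^Y$ are explicit. Put
$$\lambda=\partial_sG_1+\partial_yG_1\,\varphi_1,\qquad\nu=\partial_yG_2-\psi_1\,\partial_yG_1,\qquad\mu=\partial_yQ^Y.$$

The matrix $\lambda$ is the differential of the finite map $V\to V'$, so it is generically invertible. Comparing the terms of degree less than $n$ in \eqref{eqgraph}, we see inductively that $\psi_1,\dots,\psi_{n-1}$ have explicit coefficients. The terms of degree $n$ give
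\begin{equation}\label{eqtop}
\nu\varphi_n=\psi_n\circ\lambda+\Theta,\qquad\mu\varphi_n=\Theta'.
\end{equation}
Here the coefficients of $\Theta$ and $\Theta'$ are universal polynomials in the Taylor coefficients of $G$ and $Q^Y$, and in the coefficients of $\varphi_i,\psi_i$ for $i<n$. So they are explicit.

At the generic points of $Y$, the matrix $dQ^Y$ has rank $m=\operatorname{codim}Y$. The stacked matrix $(dQ^Y,dG)$ has rank $N$ there, because $F^\ell|_Y$ is finite. Each of these facts is witnessed by a minor whose numerator is a polynomial over $K$ of moderate degree. By the choice of $Y$, both facts also hold at the generic point of $V$.

As $dQ^Y$ kills $TV$, it follows that $\mu$ has rank $m$. Moreover, $\nu$ is injective on $\ker\mu$. Indeed, if $\mu v=\nu v=0$, then $(0,v)\in TY$ and $dG(0,v)\in TV'=dG(TV)$. Since $dG$ is injective on $TY\supseteq TV$, we get $(0,v)\in TV$, that is, $v=0$.

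Select rows $\nu_0$ of $\nu$ such that the matrix $\binom{\mu}{\nu_0}$ is invertible. The subscript $0$ will denote the same selection of rows elsewhere. Define $\varphi'_n$ by
$$\nu_0\varphi'_n=\Theta_0,\qquad\mu\varphi'_n=\Theta'.$$
Its coefficients are explicit, and \eqref{eqtop} gives
\begin{equation}\label{eqerror}
\varphi_n-\varphi'_n=\iota\big((\psi_n\circ\lambda)_0\big),\qquad\text{where }\iota=(\nu_0|_{\ker\mu})^{-1}.
\end{equation}

\medskip\noindent\emph{Step 2: the size of the error.}
Remove from $S$ the points outside the chart, the zeros of the denominator of $G$, and the zeros of
$$\det\partial_yQ^V,\qquad(\det\partial_{y'}Q^{V'})\circ G,\qquad\det\tbinom{\mu}{\nu_0}.$$
Let $S_0$ be the remaining set. The coefficients of $\varphi_i,\psi_i,\varphi'_n$ and $\iota$ are regular at its points. The removed points lie on a hypersurface of moderate degree which does not contain $V$. So a polynomial of moderate degree which vanishes on $S_0$ vanishes on $V$.

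Let $x\in S_0$. By Lemma \ref{lemjets}, we have at $x$
\begin{equation}\label{eqjets}
h^+(\varphi_1,\dots,\varphi_n,\psi_1,\dots,\psi_n)\leq c_n\log D.
\end{equation}
The essential point is that $c_n$ does not depend on $A$.

The points $F^jx$ with $j\leq\ell$ have $\hh\leq1$, hence bounded height. The chain rule, with a standard chart around each of them, gives $h^+(dG)\leq c\ell$. Lemma \ref{lemjets} in order one shows that $\psi_1$, and some basis of $\ker\mu=T_xY\cap\{s=0\}$, have $h^+\leq c\log D$. Therefore $h^+(\iota)\leq c(\ell+\log D)$, where $c$ does not depend on $n$.

Let $w\in\sW$. The partial derivatives of the polynomial map $F$ have coefficients of absolute value at most $\rho$. So those of $F^\ell$ have coefficients of absolute value at most $\rho^\ell$. Also $\|F^\ell\tilde x\|_w=\|\tilde x\|_w^{q^\ell}$ for any vector $\tilde x$. The quotient rule then gives
$$\|\lambda\|_w\leq\rho^\ell\max(1,\|z'(F^\ell x)\|_w)^2\max(1,\|\varphi_1\|_w).$$
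Since $\psi_n$ is homogeneous of degree $n$, we deduce from \eqref{eqerror} that
\begin{equation}\label{eqsmall}
\|\varphi_n-\varphi'_n\|_w\leq\rho^{n\ell}u_{x,w},\qquad\int_{\sW}\log u_{x,w}\,dw\leq c\ell+c_n\log D,
\end{equation}
for some $u_{x,w}\geq1$.

\medskip\noindent\emph{Step 3: an exact differential equation.}
Let $a$ be a coefficient of $\varphi_n$, and let $a'$ be the corresponding coefficient of $\varphi'_n$. We apply Lemma \ref{lemrational} with $L=c_nq^\ell D$ and $T=c_n$.

By implicit differentiation of $Q^V$, the functions $a$ and $b$ are quotients of polynomials in $z$ of moderate degree by powers of $\det\partial_yQ^V$. The same holds for all elements of $\sF_{i_0}+a\sF_{i_0}$, so none of them vanishes on $S_0$ unless it is zero. The remaining hypotheses are \eqref{eqjets} and \eqref{eqsmall}.

The second alternative of the lemma would give
$$n\ell\leq c\ell+c_n\log D,$$
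with $c$ independent of $n$ and $A$, and $c_n$ independent of $A$. We exclude it by choosing first $n\geq c+2$ and then $A>c_n$. Thus every coefficient of $\varphi_n$ is a quotient of polynomials in $(z,b)$ over $K$ of moderate degree.

Put $u=(z,b)$. Its length is bounded by a constant $M$. The derivative of an entry of $u$ with respect to $s_i$ is $0$, $1$, or an integer multiple of a coefficient of $\varphi_1,\dots,\varphi_n$. So there are polynomials $\Gamma,\Gamma_{ij}\in K[U]$ of moderate degree such that
$$\Gamma(u)\frac{\partial u_j}{\partial s_i}=\Gamma_{ij}(u),\qquad\Gamma(u)\neq0\quad\text{in }\Qb(V).$$

\medskip\noindent\emph{Step 4: the family.}
Consider the derivations $\partial_i=\sum_j\Gamma_{ij}\,\partial/\partial U_j$ of $K[U]$. Choose a smooth point $x\in V(\Qb)$ where $s$ is a system of local coordinates and $\Gamma(u(x))\neq0$. Put $u_0=u(x)$.

Let $P(z)$ be a polynomial of degree at most $D$, viewed as a polynomial in the first $N$ variables $U_j$. By B\'ezout's theorem, $P$ vanishes on $V$ if and only if $P|_V$ vanishes at $x$ to order greater than $D^2$. This is equivalent to
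$$(\partial_{i_1}\cdots\partial_{i_t}P)(u_0)=0\qquad\text{for all }0\leq t\leq D^2\text{ and all }i_1,\dots,i_t.$$
This is a linear system in the at most $(D+1)^N$ coefficients of $P$. Its entries are values at $u_0$ of polynomials over $K$ of moderate degree. By Cramer's rule, its solution space is spanned by vectors whose entries are again such values. Homogenizing these solutions to degree $D$ gives the required $P_\nu$. \qed

\section{Preperiodic points}\label{secprep}
We let $F$ act diagonally on powers of $\P^N$. For $Z\subseteq(\P^N)^i\times\P^N$ and $a\in(\P^N)^i$, we denote by $Z_a\subseteq\P^N$ the fibre over $a$. When $i=0$, this is $Z$ itself.

\subsection{Fibres of preperiodic subvarieties}
\begin{pro}\label{profibre}
There are constants $k$ and $C_4$ with the following property. Let $V$ be irreducible of degree at most $D$, with a $D^{C_4}$-rich subset $S$. Then there are integers $0\leq i<k$ and $0\leq j\leq C_4\log D$, a point $a\in S^i$, and an equidimensional $Z\subseteq(\P^N)^{i+1}$ cut out by forms of degree $D^{C_4}$, such that
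\begin{equation}\label{eqfibre}
F^{j+1}(Z)=F^j(Z),\qquad V\subseteq Z_a,\qquad\dim Z_a=\dim V.
\end{equation}
\end{pro}
\begin{proof}
We may assume $r=\dim V<N$. Take $M$, $P_\nu$ and $u_0$ from Proposition \ref{profamily}, and put $k=M+1$. The equations $P_\nu(U,x^{(t)})=0$, for $1\leq t\leq k$, define a $K$-subvariety of $\A^M\times(\P^N)^k$ whose fibre over $u_0$ is $V^k$. A $K$-component containing this fibre has dimension at most $M+kr$. Let $X$ be the closure of its projection to $(\P^N)^k$. Then
$$V^k\subseteq X,\qquad\dim X<k(r+1),\qquad\deg X\leq D^c.$$

Every monomial of multidegree $(q,\dots,q)$ is a monomial of degree $q$ in the Segre coordinates. So the diagonal action of $F$ extends to a map of the form \eqref{eqF} on the ambient projective space. The coefficients of its error terms are fixed integer polynomials in $\mathbf f$ without constant term. This map is admissible over $K$, of a type determined by that of $F$. On $(\P^N)^k$ its canonical height is the sum of the canonical heights of the coordinates. Hence $S^k$ is $D^{C_4}/k$-rich in $V^k$.

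Apply Lemma \ref{lemhull} to $V^k\subseteq X$, taking for exponent the constant $C_2$ of this new type. Then apply Proposition \ref{prorational}. If $C_4$ is large, we obtain a $K$-irreducible $Y$ with $V^k\subseteq Y\subseteq X$, and an integer $D'\leq D^{C_4}$, such that:
\begin{itemize}
\item $\deg Y\leq D'$, and $F^{j+1}(Y)=F^j(Y)$ for some $j\leq C_4\log D$;
\item every form over $K$ of degree $D'$ which vanishes on $S^k$ vanishes on $Y$.
\end{itemize}

Let $Y_i$ be the projection of $Y$ to the first $i$ factors, so that $Y_0$ is a point. As $\dim Y_k<k(r+1)$, there is $i<k$ with $\dim Y_{i+1}\leq\dim Y_i+r$. Put $Z=Y_{i+1}$. The first two conditions of \eqref{eqfibre} hold for every $a\in S^i$, and if $i=0$ so does the third.

Suppose that $i>0$. A general fibre of $Z\to Y_i$ has dimension at most $r$. So some linear subspace $\Pi\subset\P^N$ of codimension $r+1$, defined over $K$, misses one of the fibres. The points whose fibre meets $\Pi$ form a proper $K$-subvariety $Y'\subset Y_i$ of degree at most $D'$.

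Choose a form of degree $D'$ over $K$ which vanishes on $Y'$ but not on $Y_i$. In each of the remaining $k-i$ factors, multiply it by the $D'$-th power of a coordinate which does not vanish on $V$. The product does not vanish on $Y$, hence not on $S^k$. So there is a point $a\in S^i\setminus Y'$. Its fibre misses $\Pi$, and therefore has dimension at most $r$.
\end{proof}

The next lemma holds over any algebraically closed field.

\begin{lem}\label{lemfibre}
Suppose that $V$ is irreducible, $Z$ is equidimensional and \eqref{eqfibre} holds. Then $\deg F^n(V)$ is bounded. If $a$ is preperiodic, then $V$ is preperiodic.
\end{lem}
\begin{proof}
Let $Z'$ be a component of $Z$ containing $\{a\}\times V$. Each $F^n(Z')$ is a component of $F^n(Z)$, so only finitely many varieties $F^n(Z')$ occur. Let $\widetilde Z_n$ be the normalization of $F^n(Z')$, with its projection $\pi_n$ to $(\P^N)^i$. The map $F^n$ lifts to a finite surjection $g\colon\widetilde Z_0\to\widetilde Z_n$.

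Choose a component $\widetilde V$ of $\pi_0^{-1}(a)$ which maps onto $V$. The set $g^{-1}(\pi_n^{-1}(F^na))$ is the disjoint union of the finitely many fibres $\pi_0^{-1}(a')$ with $F^na'=F^na$. So $\widetilde V$ is one of its components. Since $\widetilde Z_n$ is normal, the going-down theorem shows that $g(\widetilde V)$ is a component of $\pi_n^{-1}(F^na)$.

Thus $F^n(V)$ is the image in $\P^N$ of a component of a fibre of one of finitely many projective morphisms. Such images have bounded degree. If $a$ is preperiodic, only finitely many fibres occur, so $V$ has a finite orbit.
\end{proof}

\subsection{Proof of Theorem \ref{thmbog}}
Let $K\subset\C_p$ be a number field containing the coefficients of $F$, and let $E$ be its closure. Passing to an iterate changes neither $\hh$ nor the hypothesis on $V$. So we may assume that $q$ is a power of the cardinality of the residue field of $E$. Then $(K,F)$ is admissible for some $B$.

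If the conclusion fails with $C=C_4$, then $V$ has a $D^{C_4}$-rich subset. By Proposition \ref{profibre} and Lemma \ref{lemfibre}, the sequence $\deg F^n(V)$ is bounded, a contradiction. \qed

\subsection{Proof of Theorem \ref{thmmain}}
We use the following lemma, which is proved in the appendix.

\begin{lem}\label{lemspec}
Let $F$ be a lift of Frobenius on $\P^N_{\C_p}$. After replacing $F$ by an iterate, there are a finitely generated $\Q$-algebra $\sR\subset\C_p$ containing its coefficients $\mathbf f$, and a type $(N,E,q,B)$, such that:
\begin{enumerate}
\item some embedding $\sR\to E$ sends $\mathbf f$ into the maximal ideal;
\item the points $t\in(\Spec\sR)(\Qb)$ for which $(\Q(t),F_t)$ is admissible of this type are Zariski dense in $\Spec\sR$.
\end{enumerate}
\end{lem}

Replace $F$ by this iterate, and let $k$ and $C_4$ be the constants of this type. We claim the following.

\medskip
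$(*)$ \emph{Let $V\subseteq\P^N_{\C_p}$ be irreducible of degree at most $D$. If every form of degree at most $D^{C_4}$ which vanishes on $V\cap\Prep$ vanishes on $V$, then $V$ is preperiodic.}
\medskip

By linear algebra, a finite subset $S\subseteq V\cap\Prep$ already has the stated property. Spread out $V$ and $S$ over a finitely generated algebra $\sR'$ with $\sR\subseteq\sR'\subset\C_p$. For the $\Qb$-points $t$ of a dense open subset of $\Spec\sR'$, the following hold:
\begin{itemize}
\item $V_t$ is irreducible of degree at most $D$;
\item the points of $S_t$ are preperiodic under $F_t$;
\item every form of degree at most $D^{C_4}$ which vanishes on $S_t$ vanishes on $V_t$.
\end{itemize}
The map $\Spec\sR'\to\Spec\sR$ is dominant. So the points $t$ lying over those of Lemma \ref{lemspec}(2) are dense in this open set. For them $S_t$ is $D^{C_4}$-rich, and the conclusion of Proposition \ref{profibre} holds for $(F_t,V_t,S_t)$.

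That conclusion involves finitely many choices of $i$, $j$ and $a$, and a subvariety $Z$ in a bounded family. Equidimensionality and \eqref{eqfibre} are constructible conditions. By Chevalley's theorem, the conclusion is a constructible condition on $t$. It holds on a dense set, hence at the generic point, that is, for $(F,V,S)$. Lemma \ref{lemfibre} now proves $(*)$.

Let $V$ be any subvariety of degree at most $D$. For each component which is not preperiodic, $(*)$ gives a form of degree at most $D^{C_4}$ which vanishes on its preperiodic points but not on the whole component. Replace the component by the zero set of this form in it. The new subvariety has the same preperiodic points and has degree at most $D^{C_4+1}$. The largest dimension of a non-preperiodic component has dropped.

After $N+1$ rounds we reach a subvariety of $V$, of degree at most $D^{(C_4+1)^{N+1}}$, which contains $V\cap\Prep$ and has only preperiodic components. Periodic points of a polarized endomorphism of a projective variety are Zariski dense \cite[Theorem 5.1]{Fa}. So preperiodic points are dense in each of these components, and our subvariety is the closure of $V\cap\Prep$. \qed

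\section{Periodic points}\label{secper}
\subsection{Passing to a Galois conjugate}
Theorem \ref{thmper} is unchanged if we replace $F$ by an iterate, or conjugate everything by an automorphism of the abstract field $\C_p$. The embedding of Lemma \ref{lemspec}(1) extends to such an automorphism. We may therefore assume that $F$ is defined over $E$, and that $q$ is a power of the cardinality of its residue field.

Let $\sigma$ be a continuous automorphism of $\C_p$ over $E$ which induces the $q$-th power map on the residue field. Periodic points are algebraic over $E$, because each $F^n$ has finitely many fixed points. As in \cite{MS} and \cite[Section 4]{Xie}, we have
$$F(x)=\sigma(x)\qquad\text{for all }x\in\Per.$$
Indeed, both sides are periodic and have the same reduction, and $F$ strictly decreases distances in $(0,1)$ by \eqref{eqcontract}.

Thus $\Phi=\sigma^{-1}\circ F$ fixes $\Per$ pointwise. It sends an irreducible subvariety $W$ to an irreducible subvariety of the same dimension and of degree at most $q^N\deg W$.

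\subsection{Proof of Theorem \ref{thmper}}
We use the bounds of Chardin \cite{Ch} and Chardin--Philippon \cite[Corollaire 3]{CP}; see also \cite[Section 2.2]{Ma}. Let $X\subset\P^N$ be a union of $r$-dimensional components of a subvariety cut out by forms of degree at most $L$. Then for $t>NL$,
\begin{equation}\label{eqCP}
\binom{t-NL+r}{r}\deg X\leq H_X(t)\leq\binom{t+r}{r}\deg X.
\end{equation}
Fix an integer $A>\max(q,N)$ with $(1+q^{-N})(1-N/A)^N>1$, and put $c=A^{N+1}$.

\begin{lem}\label{lemper}
Let $V_0$ be irreducible, and let $S\subseteq V_0\cap V\cap\Per$ be nonempty. Assume that every form of degree at most $c\delta$ which vanishes on $S$ vanishes on $V_0$. Then there is an irreducible periodic $W$ with $S\subseteq W\subseteq V$ and $\dim W\geq\dim V_0$.
\end{lem}
\begin{proof}
Let $Z_L$ be the common zero set of the forms of degree at most $L$ which vanish on $S$. It is defined over $\overline E$, and $Z_\delta\subseteq V$. If $P$ vanishes on $S$, then so does $P^\sigma\circ F$. Hence $\Phi(Z_{qL})\subseteq Z_L$.

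For $L\leq c\delta$, let $r(L)$ be the largest dimension of an irreducible subvariety of $Z_L$ containing $S$. This function is nonincreasing, and it lies between $\dim V_0$ and $N$. So $r(L)=r(AL)=r$ for some $L=A^i\delta$ with $0\leq i\leq N$.

Choose an irreducible $W\subseteq Z_{AL}$ of dimension $r$ containing $S$. Both $W$ and $\Phi(W)$ contain $S$ and lie in $Z_L$, so both are components of $Z_L$. If they were distinct, \eqref{eqCP} and the choice of $A$ would give
$$H_{W\cup\Phi(W)}(AL)\geq(1+q^{-N})\deg\Phi(W)\binom{AL-NL+r}{r}>H_{\Phi(W)}(AL).$$
Some form of degree $AL$ would then vanish on $\Phi(W)\supseteq S$ but not on $W$. This contradicts $W\subseteq Z_{AL}$.

Hence $F(W)=\sigma(W)$. Since $W$ is defined over a finite extension of $E$, we get $F^n(W)=\sigma^n(W)=W$ for some $n\geq1$.
\end{proof}

Call an irreducible periodic subvariety of $V$ maximal if it lies in no larger one. We construct finite sets $\mathcal C_m$ of irreducible subvarieties of codimension $m$, of total degree at most $(c\delta)^m$, such that every maximal periodic subvariety of codimension at least $m$ lies in a member of $\mathcal C_m$.

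Put $\mathcal C_0=\{\P^N\}$. Suppose that $V_0\in\mathcal C_m$ contains a maximal periodic subvariety $Z$ of codimension greater than $m$. Put $S=V_0\cap V\cap\Per$. By \cite[Theorem 5.1]{Fa}, the closure of $S$ contains every such $Z$. The conclusion of Lemma \ref{lemper} would contradict the maximality of $Z$. So some form of degree at most $c\delta$ vanishes on $S$ but not on $V_0$. We put the components of its zero set in $V_0$ into $\mathcal C_{m+1}$. Doing this for all such $V_0$ completes the induction.

The maximal periodic subvarieties of dimension $j$ belong to $\mathcal C_{N-j}$, so their total degree is at most $(c\delta)^{N-j}$. In particular there are finitely many maximal periodic subvarieties. They cover $V\cap\Per$, and periodic points are dense in each. So they are the components of the closure of $V\cap\Per$. \qed

\section{Appendix}
\subsection{Proof of Lemma \ref{lemspec}}
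We view $\Qb$ inside $\C_p$. Let $\xi=(\xi_1,\dots,\xi_d)$ be a transcendence basis of $\Q(\mathbf f)$. Choose a nonzero $g\in\Q[\xi]$ such that $\sR=\Q[\xi,1/g,\mathbf f]$ is finite \'etale over $\Q[\xi,1/g]$, say of degree $n$. Put $X=\Spec\sR$.

The subset $\Omega\subseteq X(\C_p)$ where $\|\mathbf f\|<1$ is open and nonempty. Its image under $\xi$ is open, so it contains a point $\alpha\in\Qb^d$. Choose a point of $\Omega$ over $\alpha$, and a finite extension $E$ of $\Q_p$ over which it is defined. By the inverse function theorem, there is an $m$ with
$$\alpha+p^m\Z_p^d\subseteq\xi\big(\Omega\cap X(E)\big).$$
The left side contains a point whose coordinates are algebraically independent over $\Q$. A point of $\Omega\cap X(E)$ over it gives the embedding in (1).

For (2), let $\mathcal T$ be the backward orbit of the fixed point $0$ under $z\mapsto(z^p-z)/p$. This map is a known source of totally $p$-adic numbers of small height; see \cite{PS}. The set $\mathcal T$ is Galois stable, and it has bounded height because its points are preperiodic. By Hensel's lemma, it is an infinite subset of $\Z_p$.

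Let $\zeta\in\mathcal T^d$ satisfy $g(\alpha+p^m\zeta)\neq0$. Let $O$ be the orbit of $\alpha+p^m\zeta$ under $\Gal(\Qb/\Q(\alpha))$. The set $\xi^{-1}(O)$ has $n|O|$ points, and at least $|O|$ of them lie in $\Omega\cap X(E)$. So it contains an orbit of $\Gal(\Qb/\Q(\alpha))$ of which a proportion at least $1/n$ lies in $\Omega\cap X(E)$.

Let $t$ be a point of this orbit. The set $\sW$ attached to $(\Q(t),F_t)$ has measure at least $1/(n[\Q(\alpha):\Q])$. Each entry of $\mathbf f$ satisfies a fixed monic equation over $\Q[\xi,1/g]$, so $h^+(\mathbf f(t))$ is bounded independently of $\zeta$. As $\zeta$ varies, the points $t$ are dense in $X$, because their images are dense in $\A^d_\Q$.

Finally, pass to an iterate for which $q$ is a power of the cardinality of the residue field of $E$. The new coefficients are integer polynomials in $\mathbf f$ without constant term. So the properties above persist, and (2) holds for a suitable $B$. \qed

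\end{document}
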